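\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{notation}[prop]{Notation}
\newtheorem{claim}[prop]{Claim}

\def\E{\mathbb{E}} \def\P{\mathbb{P}} \def\R{\mathbb{R}} \def\Z{\mathbb{Z}}
\def\LL{\mathfrak{L}} \def\dd{\mathrm d} \def\ee{\mathrm{e}}
\def\eps{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\le}{\leqslant} \renewcommand{\ge}{\geqslant}

\begin{document}

\title[Prescribed oscillations for ferromagnetic Glauber dynamics]
{Prescribed oscillations for ferromagnetic Glauber dynamics and applications
to non-Gibbsian stationary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Stochastic Ising model, Gibbs measures, Periodic orbits,
Monotone coupling, Censoring}

\subjclass[2020]{60K35, 82C20, 82C22}

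\begin{abstract}
Holley and Stroock proved that, in dimensions one and two, the stationary
measures of a finite range stochastic Ising model are Gibbs measures, whether or
not the model is translation invariant. We show that this fails in high
dimension, even for the nearest neighbor ferromagnet in zero field on a subset
of $\Z^d$. For a suitable subset, the heat-bath dynamics has orbits, defined for
all real times, along which the sign of the magnetization at a given site
follows any prescribed signal whose switching times are far enough apart. As
applications, this reversible and attractive dynamics has periodic orbits,
stationary measures which are not Gibbs measures, and positive topological
entropy as a flow on probability measures.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and motivations}

We study the Glauber dynamics of the ferromagnetic Ising model, in zero external
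field, on an infinite subset $V$ of $\Z^d$. This section presents the problem and
the construction informally. The definitions are in section~\ref{s:def}.

\subsection{Glauber dynamics and Gibbs measures}

Each \textit{site\/} of $V$ carries a \textit{spin\/} $+1$ or $-1$, which is
resampled at rate $1$ from its equilibrium distribution given the neighboring
spins. Every Gibbs measure is reversible for this dynamics. When $V$ is finite,
the free energy decreases with time, and the distribution of the process
converges to the Gibbs measure.

When $V$ is infinite, free energy can enter a finite region through its boundary.
The flux is at most proportional to the size of the boundary, while dissipation
takes place in the bulk, and one may hope that, in $\Z^d$, the flux is too small
to keep the system out of equilibrium. This leads to two questions. Is every
stationary measure a Gibbs measure? Is every periodic orbit constant?

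\subsection{Earlier results}

Holley~\cite{Hol} answered the first question positively, in every dimension,
when the model and the measure are both translation invariant. Without this
assumption, the question is a classical open problem in dimensions $d\ge3$,
see~\cite{Lig}, chapter IV. The results of the literature which are closest to
ours are the following.

\begin{enumerate}
\item In dimensions $1$ and $2$, both answers are positive, with no assumption of
translation invariance on the model or on the measure. This is due to Holley and
Stroock~\cite{HolStr} for stationary measures, and to Jahnel and
K\"oppl~\cite{JahKop} for periodic orbits. The authors of~\cite{JahKop} expect a
similar result in dimensions $d\ge3$.
\item On regular trees, Lammers and Toninelli~\cite{LamTon} constructed
stationary measures which are not Gibbs measures, at low temperature and for
suitable non-uniform couplings. There, the boundary of a region is comparable to
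its volume.
\item Particle systems which are not reversible can have periodic orbits in
dimensions $d\ge3$, see Jahnel and K\"ulske~\cite{JahKul}.
\end{enumerate}

We show that both answers are negative when $d$ is large. The counterexample uses
no multi-spin interaction, no frustration and no external field: the only thing
we choose is the set $V$. Furthermore, periodicity plays no special role, since
the magnetization at one site can follow any slow enough signal.

\subsection{Driving a ferromagnet from infinity}

Our plan is to impose a time-dependent boundary condition very far away, to show
that a given site responds, uniformly in the distance to the boundary, and to let
the boundary go to infinity. The difficulty is that transmission over a long
distance is slow, and blurs the switching times of a signal.

The set $V$ is a regular tree whose edges are replaced by long and thin
rectangles. We cut it into finite \textit{blocks}. Each block has one output and
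many inputs, and the inputs are the outputs of larger and slower blocks. A block
computes the sign of the average of its inputs, even when this average is very
small. This has two consequences.

First, a fast signal can be assembled from slow ones. Deal out the switching
times of the signal, in turn, to $B$ groups of inputs, with $B$ odd. Each group
switches $B$ times less often than the signal, and the majority of the groups is
the signal.

Second, precision can be restored. The inputs of a group switch at imprecise
times, but they are numerous and almost independent, hence their average crosses
zero at a precise time. This use of redundancy is in the spirit of von
Neumann~\cite{Neu}.

Since the dynamics is reversible, each block acts back on its inputs, and most of
the work goes into controlling this. We first study a system whose boundary spins
switch at most once, and upwards. The censoring inequality of Peres and
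Winkler~\cite{PerWin} reduces this study to equilibrium estimates. Then we show
that, around each switching time, the true system coincides with such a system
with high probability. The reason is that, between two switching times, a block
is saturated and no discrepancy can cross it. To deduce this from equilibrium
estimates, we compare the dynamics to those with extreme boundary conditions, as
Martinelli and Olivieri~\cite{MarOli} do. Our bounds on relaxation times follow
Berger, Kenyon, Mossel and Peres~\cite{BKMP}.

\subsection{Organization of the paper}

In section~\ref{s:def}, we construct the dynamics and collect four general
lemmas. The results are stated in section~\ref{s:stat}. The main one is proved in
section~\ref{s:proof}. In section~\ref{s:appli}, we deduce the others and we
indicate what our construction does not cover.

\section{Formal setting}\label{s:def}

\subsection{Definitions and notations}

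Let $V\subset\Z^d$ and $\beta>0$. For sites $z$ and $z'$ in $V$, write $z\sim z'$
if they are nearest neighbors. We identify the signs $\pm$ with $\pm1$. For every
configuration $\sigma$ in $\{\pm\}^V$, site $z$ and sign $s$, let $\sigma^{z,s}$
denote $\sigma$ with its spin at $z$ replaced by $s$, and let
$$
p_z(s,\sigma):=\frac12\Big(1+s\tanh\Big(\beta\sum_{z'\sim z}\sigma(z')\Big)\Big).
$$
The \textit{Glauber dynamics on $V$\/} is the Feller process whose generator acts
on local functions by
$$
\LL f(\sigma):=\sum_{z\in V}\sum_{s=\pm}p_z(s,\sigma)\,(f(\sigma^{z,s})-f(\sigma)).
$$
Its semigroup is $(P_t)_{t\ge0}$. Local functions form a core for $\LL$. The Gibbs
measures are those of the Hamiltonian $-\beta\sum\sigma(z)\sigma(z')$, where the
sum runs over the edges, and they are reversible. See~\cite{Lig}, chapters I and
IV.

\begin{definition}[Entire orbits]
An entire orbit is a family $(\nu_t)_{t\in\R}$ of probability measures on
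$\{\pm\}^V$ such that $\nu_tP_{t'-t}=\nu_{t'}$ for every $t\le t'$.
\end{definition}

\begin{definition}[Signals]
A signal is a function $b:\R\to\{\pm\}$ such that $b=(-1)^q$ on $[t_q,t_{q+1})$,
for an increasing sequence $(t_q)_{q\in\Z}$, unbounded in both directions. The
times $t_q$ are the switching times of $b$. The signal is $T$-slow if
$t_{q+1}-t_q\ge T$ for every $q$.
\end{definition}

\subsection{Finite systems with moving boundary conditions}

Attach to every site a Poisson process of rate $1$ on $\R$, and to every point of
these processes a uniform mark in $[0,1]$, all independently. The same points and
marks are used for every process below.

Let $\Lambda\subset V$ be finite, and let $\partial\Lambda$ denote the set of the
sites of $V\setminus\Lambda$ with a neighbor in $\Lambda$. A \textit{solution on
$\Lambda$\/} is a c\`adl\`ag path $(X_t)_{t\in\R}$ in
$\{\pm\}^{\Lambda\cup\partial\Lambda}$ with the following property. The spin at
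$z\in\Lambda$ changes only at the Poisson times of $z$, and at such a time $t$,
$X_t(z)=+$ if and only if the mark is at most $p_z(+,X_{t^-})$. The restriction of
$X$ to $\partial\Lambda$ is its \textit{boundary trajectory}.

Almost surely, there are intervals arbitrarily far in the past during which every
site of $\Lambda$ is updated and every mark is small enough to force the value
$+$. Hence, as in coupling from the past~\cite{ProWil}, every boundary trajectory
determines a unique solution. We use the following facts without further mention.

\begin{itemize}
\item A solution on $\Lambda$ is a solution on every subset of $\Lambda$.
\item The solution is a nondecreasing function of the boundary trajectory.
\item If two paths follow the update rule on $\Lambda$ during $[t,t']$, and are
ordered on $\Lambda$ at time $t$ and on $\partial\Lambda$ during $[t,t']$, then
they are ordered on $\Lambda$ during $[t,t']$. The same holds with equalities.
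\item If the boundary trajectory is constant, the solution is stationary and its
marginals are the corresponding Gibbs measure on $\Lambda$.
\end{itemize}

Given a constant boundary condition, say that \textit{$\Lambda$ coalesces during
$[t,t']$\/} if the two paths started at time $t$ from the all-plus and all-minus
configurations on $\Lambda$ agree at time $t'$.

\begin{lemma}[Local coalescence]\label{l:loc}
Let $Q$ be the solution on $\Lambda$ with a constant boundary condition, and
assume that $\Lambda$ coalesces during $[t,t']$. If $X$ is a solution on
$C\subset\Lambda$ and $X=Q$ on $\partial C$ during $[t,t']$, then $X_{t'}=Q_{t'}$
on $C$.
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:loc}]
The two extreme paths enclose $Q$, hence they enclose $X$ on $\partial C$ during
$[t,t']$. They enclose $X$ on $C$ at time $t$, hence also at time $t'$.
\end{proof}

\begin{lemma}[Persistence of discrepancies]\label{l:pers}
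Let $X$ and $X'$ be solutions on two sets which contain $z$, with boundary
trajectories independent of the marked Poisson processes. Then
$$
\P[X_t(z)\ne X'_t(z)\mbox{ for some }t\in[a,a']]
\le\ee\int_a^{a'+1}\P[X_t(z)\ne X'_t(z)]\,\dd t.
$$
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:pers}]
Condition on the boundary trajectories. The first time $t\ge a$ of discrepancy at
$z$ is a stopping time. With conditional probability $1/\ee$, the site $z$ is not
updated during the next unit of time.
\end{proof}

\subsection{Two known inequalities}

In the two lemmas below, $\Lambda$ is finite, the boundary condition is constant,
and $\pi$ is the Gibbs measure on $\Lambda$.

\begin{lemma}[Censoring]\label{l:cens}
Assume that the density of the initial distribution with respect to $\pi$ is a
nonincreasing function of the configuration. Then so is the density at every
later time. Furthermore, suppressing the updates in a deterministic set of sites
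and times makes the distribution at every later time stochastically smaller. The
symmetric statement holds for nondecreasing densities.
\end{lemma}

This is lemma 2.1 and theorem 1.1 of~\cite{PerWin}, with the comment which follows
that theorem, applied conditionally on the Poisson times.

\begin{lemma}[Cut-width]\label{l:cut}
Assume that the degrees are at most $\Delta$, and that $\Lambda$ can be ordered in
such a way that at most $\kappa$ edges join any initial segment to the rest of
$\Lambda$. Then the inverse of the spectral gap is at most
$2(\#\Lambda)\,\ee^{(4\kappa+2\Delta)\beta}$.
\end{lemma}

This is proposition 1.1 of~\cite{BKMP}, which is stated there without boundary
condition. The proof compares two configurations to the pair obtained by
exchanging them on an initial segment. A boundary condition only adds one-site
terms to the Hamiltonian, and these cancel in the comparison.

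\section{Statement of the main results}\label{s:stat}

\begin{theorem}[Prescribed oscillations]\label{t:main}
There exists an integer $d_0$ such that, for every $d\ge d_0$ and $\beta\ge2$, one
can find a connected set $V\subset\Z^d$, a site $o$ in $V$ and a time $T>0$ with
the following property. For every $T$-slow signal $b$, the Glauber dynamics on $V$
has an entire orbit $(\nu_t)_{t\in\R}$ such that
$$
b(t)\int\sigma(o)\,\nu_t(\dd\sigma)\ge\frac12
$$
for every $t$ at distance at least $T/4$ from the switching times of $b$. If $b$
is $\Theta$-periodic, the orbit can be chosen $\Theta$-periodic.
\end{theorem}

Theorems~\ref{t:per}, \ref{t:gibbs} and~\ref{t:ent} follow from
theorem~\ref{t:main} and concern the same dynamics.

\begin{theorem}[Periodic orbits]\label{t:per}
Every real number $\Theta\ge2T$ is the smallest period of a nonconstant periodic
orbit.
\end{theorem}

\begin{theorem}[Non-Gibbsian stationary measures]\label{t:gibbs}
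There exists a stationary measure which is not reversible, hence which is not a
Gibbs measure.
\end{theorem}

\begin{theorem}[Topological entropy]\label{t:ent}
On the space of the probability measures on $\{\pm\}^V$, with the weak topology,
the map $\nu\mapsto\nu P_T$ has topological entropy at least $\log2$.
\end{theorem}

One can extend the model to $\Z^d$ by giving the coupling $0$ to every edge not
contained in $V$, and tensorize the measures above with independent fair spins
outside $V$. This yields a nearest neighbor stochastic Ising model on $\Z^d$ whose
rates are bounded and bounded away from zero. Hence the theorems
of~\cite{HolStr} and~\cite{JahKop} do not extend to dimensions $d\ge d_0$, even
for attractive systems with spin-flip symmetry.

\section{Proof of the main result}\label{s:proof}

The set $V$ is built in section~\ref{ss:V}. Sections~\ref{ss:eq}
and~\ref{ss:rel} deal with constant boundary conditions. In
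section~\ref{ss:drive}, we define the moving boundary conditions and we state
proposition~\ref{p:ind}, which is proved by induction in
sections~\ref{ss:step}, \ref{ss:comp} and~\ref{ss:track}. The boundary is sent to
infinity in section~\ref{ss:end}.

\begin{notation}
Fix $\beta\ge2$, and let
$$
\vartheta:=\tanh\beta,\qquad m:=3^{90},\qquad D:=400,\qquad d_0:=2Dm+1.
$$
For every integer $j\ge0$, let
$$
n_j:=2^j,\qquad k_j:=4n_j,\qquad W_j:=3^{n_j},\qquad T_j:=W_j^3,\qquad
\eps_j:=m^{-12n_j}.
$$
\end{notation}

Thus $W_{j+1}=W_j^2$, and $B_j:=T_{j+1}/T_j=W_j^3$ is an odd integer. From
section~\ref{ss:eq} on, we only consider indices $j\ge j_0$, where $j_0$ is large
and depends only on $\beta$. In particular, $100\,W_{j+1}\le T_j$. Note that
$m^{n_j}$ is a fixed power of $W_j$. It is enough to treat the case $d=d_0$.

\subsection{A tree of wires}\label{ss:V}

Consider the tree of the finite words on $\{1,\ldots,m\}$, whose elements we call
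\textit{vertices}. The \textit{level\/} $|x|$ of a vertex $x$ is its length, and
$\bar x$ is its parent.

For every $k\ge1$, let $\alpha_k:=W_j^{-10}$ if $k=k_j$ for some $j$, and
$\alpha_k:=m^{-2/3}$ otherwise. Let $\ell_k$ be the smallest integer such that
$\vartheta^{\ell_k}\le\alpha_k$. Since $\ell_k=O(k)$, one can choose an integer
$L_0\ge2$ such that
$$
L_k:=L_0\,2^{\lfloor k/D\rfloor}>\ell_k
$$
for every $k\ge1$. Let $w_k:=\lceil\beta^{-1}\log L_k\rceil$.

Call the basis vectors of $\Z^{d_0}$ $e_{i,a}$, $f_{i,a}$ and $g$, where $i$ is in
$\Z/D\Z$ and $1\le a\le m$. Place the root at the origin. If $x$ has level $k$ and
last letter $a$, and if $i$ is the class of $k$, place $x$ at
$\iota(x):=\iota(\bar x)+L_ke_{i,a}$.

\begin{definition}[Wires]
With these notations, the wire of $x$ is the set of the sites
$\iota(\bar x)+f_{i,a}+p\,e_{i,a}+q\,g$, where either $0\le p<\ell_k$ and $q=0$, or
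$\ell_k\le p\le L_k$ and $0\le q\le w_k$. The first part is the stem and the second
part is the rectangle. The set $V$ is made of the points $\iota(x)$ and of the
wires.
\end{definition}

\begin{lemma}\label{l:emb}
The points $\iota(x)$ and the wires are pairwise disjoint. The only edges between
two of these pieces join $\iota(\bar x)$ to the site $(p,q)=(0,0)$ of the wire of
$x$, and $\iota(x)$ to its site $(p,q)=(L_k,0)$.
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:emb}]
The binary expansions of the coordinates of $\iota(x)/L_0$ determine $x$, hence the
points $\iota(x)$ are at mutual distances at least $2$. Let
$\Sigma_k:=L_1+\cdots+L_k$. The sum of the $e$-coordinates is $\Sigma_k$ at a
vertex of level $k$, and $\Sigma_{k-1}+p$ on its wire. If a site of a wire is
adjacent to some $\iota(x')$, then $\iota(x')$ is obtained by erasing its
$f$-coordinate. This forces $q=0$, and $p=0$ or $p=L_k$.

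Two wires with different vectors $f_{i,a}$ are at distance at least $2$. So are two
wires with the same $f_{i,a}$ and different levels, since these levels differ by at
least $D$. Two distinct wires with the same $f_{i,a}$ and the same level are
translates by a nonzero vector, whose coordinates are multiples of $L_0$ and sum to
zero. This vector has a nonzero $e$-coordinate other than the one along $e_{i,a}$,
hence the distance is again at least $2$.
\end{proof}

From now on, we identify $x$ with $\iota(x)$. A site is \textit{beyond\/} a set
$\Gamma$ if it is not in $\Gamma$ and $\Gamma$ separates it from the root.

\begin{lemma}\label{l:wire}
Summing the Boltzmann weights over the spins of the wire of a vertex $x$ of level
$k$ yields a factor proportional to $1+\theta_k\sigma(\bar x)\sigma(x)$, where
$\alpha_k/2\le\theta_k\le\alpha_k$.
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:wire}]
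The form of the factor follows from the spin-flip symmetry. Correlations multiply
in series, hence $\theta_k=\vartheta^{\ell_k+2}\rho_k$, where $\rho_k$ is the
correlation of the two bottom corners of the rectangle with free boundary. Since
$\vartheta^3\ge2/3$, it is enough to show that $\rho_k\ge3/4$.

If these corners disagree, some self-avoiding dual path joins the bottom side to
another side and crosses only edges whose ends disagree. For a given path which
crosses $r$ edges, this has probability at most $\ee^{-2\beta r}$. At most
$3^{r-1}$ such paths start from a given bottom edge. Those which end on a vertical
side have at most $2r$ possible starting edges, and those which end on the top side
satisfy $r>w_k$. Let $\zeta:=3\ee^{-2\beta}$. Then $\zeta\le0.06$ and
$L_k\zeta^{w_k}\le1$, hence the corners disagree with probability at most
$$
\frac13\sum_{r\ge1}2r\zeta^r+\frac{L_k}3\sum_{r>w_k}\zeta^r\le\frac18 .
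$$
This proves lemma~\ref{l:wire}.
\end{proof}

In equilibrium, the spins of the vertices thus form an Ising model on the tree,
with couplings $\artanh\theta_k$. At the levels other than the $k_j$, the number
$m\theta_k$ is large and the number $m\theta_k^2$ is small. The first property
yields amplification and the second one yields fast relaxation.

\subsection{Blocks in equilibrium}\label{ss:eq}

For every finite set $U$ of vertices, let $\Lambda(U)$ be the union of $U$ and of
the wires adjacent to $U$. Its boundary is made of vertices.

\begin{definition}[Blocks]
A head of stage $j$ is a vertex $v$ of level $k_j$. Its block is $A_v:=\Lambda(U)$,
where $U$ is made of $v$ and of its descendants of level less than $k_{j+1}$. The
boundary of $A_v$ is made of $\bar v$ and of the heads of stage $j+1$ which descend
from $v$, called the inputs of $v$. The screen $\Gamma_v$ is the set of the
descendants of $v$ of level $5n_j$.
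\end{definition}

Let $\pi_v^{y,\xi}[x]$ denote the mean spin at $x$ under the Gibbs measure on $A_v$
with spin $y$ at $\bar v$ and configuration $\xi$ on the inputs. A sign in place of
$\xi$ stands for a constant configuration.

\begin{lemma}[Amplification]\label{l:amp}
Let $v$ be a head of stage $j$. Let $\xi$ be a random configuration of its inputs,
bounded below by a family of i.i.d.\ signs with mean at least $2W_j^{-5}$. Then
$\E\,\pi_v^{-,\xi}[x]\ge3/4$ for every $x$ in $\Gamma_v\cup\{v\}$, and, for every $x$
in $\Gamma_v$,
$$
\E\,\pi_v^{-,\xi}[x]\ge\pi_v^{+,+}[x]-m^{-19n_j}.
$$
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:amp}]
Write $n:=n_j$ and $W:=W_j$, and call $8n-|x|$ the height of $x$. The inputs, the
screen and $v$ have heights $0$, $3n$ and $4n$. Let $r$ be the smallest integer such
that $m^r\ge W^{11}$, so that $r<n$. For every vertex $x$, let $\bar\xi_x$ be the
average of $\xi$ over the inputs which descend from $x$. By Hoeffding inequality,
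outside an event of probability at most $m^{4n}\ee^{-W/2}$,
\begin{equation}\label{e:good}
\bar\xi_x\ge W^{-5}\quad\mbox{for every $x$ of height $r$}.
\end{equation}
Fix $\xi$ such that~\eqref{e:good} holds.

We use the usual recursion for the Ising model on a tree. Let
$J:=\artanh\theta_{k_{j+1}}$, so that $W^{-20}/2\le J\le2W^{-20}$, and let
$\psi_k(h):=\artanh(\theta_k\tanh h)$. The field $H_x$ which $x$ receives from its
descendants is $H_x=mJ\bar\xi_x$ at height $1$, and, at larger heights,
$$
H_x=\sum_{x':\,\bar x'=x}\psi_{|x'|}(H_{x'}).
$$
The field $G_x$ which $x$ receives from its parent is given by
$G_v=y\artanh\theta_{k_j}$ and
$$
G_x=\psi_{|x|}\big(G_{\bar x}+H_{\bar x}-\psi_{|x|}(H_x)\big).
$$
Then $\pi_v^{y,\xi}[x]=\tanh(H_x+G_x)$. Each $\psi_k$ is odd, increasing and bounded
by $1$, and, for every $h\ge0$,
$$
\theta_k\tanh h\le\psi_k(h)\le\theta_kh,\qquad\psi_k'(h)\le4\ee^{-2h}.
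$$

\textit{Linear regime.} Let $a_1:=mJ$ and $a_{i+1}:=m\theta_{8n-i}\,a_i$. For
$i\le r$, one has $J\le a_i\le Jm^r\le2mW^{-9}$, and $|H_x|\le a_i$ at height $i$.
Since $|\psi_k(h)/\theta_k-h|\le|h|^3$, the maximum of $|H_x/a_i-\bar\xi_x|$ over
height $i$ increases by at most $a_i^2$ from height $i$ to height $i+1$. At height
$r$, it is at most $4rm^2W^{-18}\le W^{-5}/2$. Hence
$H_x\ge JW^{-5}/2\ge W^{-26}$ at height $r$.

\textit{Growth.} Let $\lambda:=m^{1/3}/4$, so that $\lambda^n\ge W^{26}$. If every
field $H_x$ at some height is at least $h>0$, every field at the next height is at
least $\lambda\min\{h,1\}$. Hence $H_x\ge\lambda$ at every height from $2n$ on. At
these heights, $\pi_v^{-,\xi}[x]\ge\tanh(\lambda-1)$, which yields the first
assertion.

\textit{Saturation.} Let $\delta H_x$ and $\delta G_x$ be the nonnegative increments
of the fields when the boundary condition $(-,\xi)$ is replaced by $(+,+)$. One has
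$\delta H_x\le m$ at height $2n$, and $\psi_k'\le m^{-21}$ on
$[\lambda-2,+\infty)$. Hence $\delta H_x\le m^{1-20n}$ at every height from $3n$ on.
At these heights, the argument of $\psi_{|x|}$ in the recursion for $G_x$ is at least
$\lambda-2$, so that
$$
\delta G_x\le m^{-21}(\delta G_{\bar x}+\delta H_{\bar x}).
$$
Since $\delta G_v\le2$, one gets $\delta H_x+\delta G_x\le3m^{1-20n}$ on $\Gamma_v$.
Adding the contribution of the event that~\eqref{e:good} fails yields the second
assertion.
\end{proof}

Let $Z_v^{y,s}$ be the solution on $A_v$ with spin $y$ at $\bar v$ and spin $s$ on
every input. Every solution on $A_v$ lies between $Z_v^{-,-}$ and $Z_v^{+,+}$.

\begin{definition}[Saturated blocks]
A solution $X$ on a set which contains $A_v$ is $s$-saturated at $v$ during a time
interval $I$ if $X=Z_v^{s,s}$ on $\Gamma_v$ during $I$.
\end{definition}

Two $s$-saturated solutions agree on the screen. If $X$ is $s$-saturated and
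$sX'\ge sX$ on $A_v$, then $X'$ is $s$-saturated.

\begin{lemma}\label{l:sat}
Let $v$ be a head of stage $j$ and $I=[a,a']$ an interval of length at most $2T_j$.
Let $X$ be a solution on a set which contains $A_v$, with a boundary trajectory
independent of the marked Poisson processes. Assume that
$$
s\,\E X_t(x)\ge\pi_v^{+,+}[x]-2m^{-19n_j}
$$
for every $x$ in $\Gamma_v$ and $t$ in $[a,a'+1]$. Then $X$ is $s$-saturated at $v$
during $I$ with probability at least $1-m^{-17n_j}$. This applies to $X=Z_v^{-s,s}$.
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:sat}]
Since $X$ and $Z_v^{s,s}$ are ordered, they differ at $x$ at time $t$ with
probability at most $m^{-19n_j}$. By lemma~\ref{l:pers}, saturation fails with
probability at most $\ee\,(2T_j+1)\,m^{n_j}m^{-19n_j}$. The last assertion follows
from lemma~\ref{l:amp} with $\xi=+$, and from the spin-flip symmetry.
\end{proof}

\subsection{Relaxation of blocks}\label{ss:rel}

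\begin{lemma}\label{l:rel}
Let $U$ be a set of vertices with levels in $[k_j,k_{j+2})$. For every constant
boundary condition, $\Lambda(U)$ coalesces during a given interval of length $W_j/2$
with probability at least $1-\exp(-W_j^{1/5})$.
\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:rel}]
Write $W:=W_j$ and $L:=L_{k_{j+2}}$. In this proof, the implicit constants depend
only on $\beta$. By the choice of $D$,
$$
L\le L_0\,2^{n_j/25}\le L_0W^{1/32}.
$$
Call $\Lambda(\{x\})$ the star of $x$. For $x$ in $U$, the star has $O(L^2)$ sites.
Order it by listing $x$, then the wires one after the other, each of them column by
column. Lemma~\ref{l:cut} applies with $\kappa=m+w_{k_{j+2}}+3$ and $\Delta=m+1$,
hence the inverse gap is $O(L^6)=O(W^{3/16})$. Every configuration of the star has
probability at least $\exp(-O(L^2))$. Hence, for every initial and boundary
conditions, after a time $W^{1/2}$, the star is within $\exp(-W^{1/4})$ of its
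equilibrium in total variation.

Divide the interval into slots of length $W^{1/2}$, and censor the updates as follows.
In one slot, only the stars of the vertices of $U$ of even level are updated, in the
next slot only those of odd level, and so on, for $\lfloor W^{1/2}/4\rfloor$ pairs of
slots. Nothing is updated afterwards. Distinct stars of the same parity are disjoint
and not adjacent. Hence, up to an error $(\#U)\,W^{1/2}\exp(-W^{1/4})$ in total
variation, each slot resamples its stars exactly.

Consider two copies of this exact scheme. The spins of the vertices follow the
alternating heat-bath dynamics of the tree model, which we couple monotonically.
Changing one neighbor of a vertex in the tree changes its probability to be $+$ by at
most $\theta_k\le m^{-2/3}$. Assume that every vertex $x$ disagrees with probability
at most $c\,m^{-|x|/2}$. After its update, $x$ disagrees with probability at most
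$$
m^{-2/3}\,(m^{1/2}+m\cdot m^{-1/2})\,c\,m^{-|x|/2}\le\tfrac12\,c\,m^{-|x|/2}.
$$
One can start with $c=m^{8n_j}$, and each pair of slots halves $c$. Once the vertices
agree, one more pair of slots makes the wires agree. Hence the two censored dynamics
started from all-plus and all-minus end at distance at most $\exp(-W^{1/4}/2)$ in
total variation.

By lemma~\ref{l:cens}, censoring increases the difference between the mean spins of
these two dynamics. Hence the two uncensored paths, which are ordered, disagree at a
given site with probability at most $\exp(-W^{1/4}/2)$. Since $\#\Lambda(U)$ is at
most a fixed power of $W$, lemma~\ref{l:rel} follows.
\end{proof}

\subsection{Driven processes and step processes}\label{ss:drive}

Fix $K\ge j_0$. For $j_0<i\le K$, attach to every head $c$ of stage $i$ two
\textit{labels}: a class $N_c$, uniform in $\Z/B_{i-1}\Z$, and a delay $\tau_c$,
uniform in
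$$
[-6W_i-\tau_i^*,\,6W_i-\tau_i^*].
$$
The constants $\tau_i^*$ are chosen in section~\ref{ss:step}. They may depend on $K$,
and $|\tau_i^*|\le3W_i$, hence $|\tau_c|\le9W_i$. The labels are independent, and
independent of the marked Poisson processes.

Let $v$ be a head of stage $j$, with $j_0\le j\le K$, and let $b$ be a $T_j$-slow
signal. We give a signal $b_u$ to every head $u$ of stage at most $K$ which descends
from $v$, starting from $b_v:=b$. Assume that $u$ has stage $i<K$, that $b_u$ is
$T_i$-slow with switching times $(t_q)$, and that $c$ is an input of $u$. Then $b_c$
switches at the times $t_q+\tau_c$ with $q$ in the class $N_c$, in the same direction
as $b_u$ does at $t_q$. Since $B_i$ is odd, these directions alternate, and $b_c$ is a
$T_{i+1}$-slow signal. In distribution, this construction does not depend on the
indexation of the switching times, and it commutes with time shifts and with the spin
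flip.

\begin{definition}[Driven processes]
For $y=\pm$, $X_v^y$ is the solution on the union of the blocks of $v$ and of these
heads, with spin $y$ at $\bar v$, and with spin $b_u(t)$ at time $t$ on the inputs of
every head $u$ of stage $K$.
\end{definition}

Assume now that $b$ switches upwards at time $0$. Say that $v$ is \textit{active}, and
let $\varphi_v:=0$. Let $u$ be active of stage $i<K$, with $b_u$ switching upwards at
time $\varphi_u$, and let $c$ be an input of $u$. If this switching time belongs to
the class $N_c$, say that $c$ is active, and let $\varphi_c:=\varphi_u+\tau_c$.
Otherwise, say that $c$ is \textit{passive}. In this case, $b_c$ is constant on the
interval with center $\varphi_u+\tau_c$ and radius $T_i$, endpoints excepted, and we
call $s_c$ its value. In both cases,
\begin{equation}\label{e:phi}
|\varphi_u+\tau_c|\le9\,(W_{j+1}+\cdots+W_{i+1})\le10\,W_{i+1}.
\end{equation}
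The $B_i-1$ switching times of $b_u$ which precede $\varphi_u$ represent each of the
other classes once, and their directions alternate. Hence $c$ is active with
probability $1/B_i$, and, if $c$ is passive, $s_c$ is a fair sign.

\begin{definition}[Step processes]
For $y=\pm$, $Y_v^y$ is the solution on the union of the blocks of the active and
passive heads, with the following boundary trajectory. The spin at $\bar v$ is $y$.
The inputs of a passive head $c$ have spin $s_c$. The inputs of an active head $u$ of
stage $K$ have spin $-$ before time $\varphi_u$, and spin $+$ from then on.
\end{definition}

The distribution of $Y_v^y$ does not depend on $b$. Let
$M_j^y(t):=\E\,Y_{v,t}^y(v)$. Since the boundary trajectory is nondecreasing in time,
$M_j^y$ is a nondecreasing function.

For a head $c$ which descends from $v$, we denote by $X_c^y$ the driven process of $c$
with signal $b_c$. If $c$ is active, $Y_c^y$ denotes the step process of $c$ associated
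to the switching time $\varphi_c$. If $c$ is passive, let $Y_c^y:=Z_c^{y,s_c}$. At the
sites where they are updated, these processes enclose those of $v$, that is,
\begin{equation}\label{e:sand}
X_c^-\le X_v^y\le X_c^+,\qquad Y_c^-\le Y_v^y\le Y_c^+.
\end{equation}

\begin{prop}\label{p:ind}
One can choose the constants $\tau_i^*$ so that the following holds for every
$j_0\le j\le K$ and every head $v$ of stage $j$.
\begin{itemize}
\item[$(\mathrm A_j)$] $M_j^+(-W_j)\le-1/2$ and $M_j^-(W_j)\ge1/2$. With probability at
least $1-m^{-17n_j}$ each, $Y_v^+$ is $-$-saturated at $v$ during $[-T_j,-W_j]$, and
$Y_v^-$ is $+$-saturated at $v$ during $[W_j,T_j]$.
\item[$(\mathrm B_j)$] $0\le M_j^+(t)-M_j^-(t)\le25\,W_j^{-2}$ for every
$|t|\le T_j/2$.
\item[$(\mathrm C_j)$] Let $b$ be a $T_j$-slow signal. Let $I$ be an interval of length
at most $2T_j$, at distance at least $W_j$ from the switching times of $b$, and let $s$
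be the value of $b$ on $I$. With probability at least $1-\eps_j$, $X_v^{-s}$ is
$s$-saturated at $v$ during $I$.
\end{itemize}
\end{prop}

The proof is by induction from $j=K$ down to $j=j_0$. The statements of index $j$
involve only the constants $\tau_i^*$ with $i>j$. In the next three sections, we fix
$j$ and $v$, we write $W:=W_j$, and we assume the statements of every index $j<i\le K$.
When $j=K$, this assumption is empty.

\subsection{Sharpness of step processes}\label{ss:step}

In this section, we choose $\tau_{j+1}^*$ if $j<K$, and we prove $(\mathrm A_j)$.

\begin{lemma}\label{l:inp}
One can choose $\tau_{j+1}^*$ so that the following holds. For every $t\ge W/2$, the
configuration of $Y_{v,t}^-$ on the inputs of $v$ is bounded below by i.i.d.\ signs
with mean at least $2W^{-5}$. For every $t\le-W/2$, the configuration of $Y_{v,t}^+$ on
the inputs of $v$ is bounded above by i.i.d.\ signs with mean at most $-2W^{-5}$.
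\end{lemma}

\begin{proof}[Proof of lemma~\ref{l:inp}]
If $j=K$, the inputs are prescribed and there is nothing to prove. Assume that $j<K$,
recall that $W_{j+1}=W^2$, and let
$$
F(t):=\frac1{12W^2}\int_{t-6W^2}^{t+6W^2}M_{j+1}^-(t')\,\dd t'.
$$
By $(\mathrm A_{j+1})$, $M_{j+1}^-\le-1/2$ before time $-W^2$, and $M_{j+1}^-\ge1/2$
after time $W^2$. Hence $F(-3W^2)\le0\le F(3W^2)$, and $F'\ge1/(12W^2)$ almost
everywhere on $[-5W^2,5W^2]$. Let $\tau_{j+1}^*$ be the zero of $F$ in $[-3W^2,3W^2]$.
For every input $c$ of $v$, $\E\,M_{j+1}^-(t-\tau_c)=F(t+\tau_{j+1}^*)$. Using
monotonicity, and $(\mathrm B_{j+1})$ at the time $-W/2-\tau_c$, one gets
\begin{align*}
\E\,M_{j+1}^-(t-\tau_c)&\ge\frac1{24W}&&\mbox{if }t\ge W/2,\\
\E\,M_{j+1}^+(t-\tau_c)&\le-\frac1{24W}+\frac{25}{W^4}&&\mbox{if }t\le-W/2.
\end{align*}

Fix $y$ and $t$. When $c$ runs over the inputs of $v$, the signs $Y_{c,t}^y(c)$ depend
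on disjoint sets of labels and of Poisson processes, and they are i.i.d. Their mean is
$$
\frac1{B_j}\,\E\,M_{j+1}^y(t-\tau_c)
+\frac{B_j-1}{2B_j}\big(\pi_c^{y,+}[c]+\pi_c^{y,-}[c]\big).
$$
By the spin-flip symmetry and lemma~\ref{l:wire},
\begin{equation}\label{e:bal}
\big|\pi_c^{y,+}[c]+\pi_c^{y,-}[c]\big|=\pi_c^{+,+}[c]-\pi_c^{-,+}[c]
\le2\theta_{k_{j+1}}\le2W^{-20}.
\end{equation}
Since $B_j=W^3$, the result follows from~\eqref{e:sand}.
\end{proof}

\begin{proof}[Proof of $(\mathrm A_j)$]
Condition on the labels. We first check that, at every time $t$, the distribution of
$Y_{v,t}^y$ has a nonincreasing density with respect to the Gibbs measure given by the
boundary condition at time $t$. Before the first change of the boundary condition, the
density is $1$. Each change raises some boundary spins, hence it multiplies the density
by a positive nonincreasing function. Between two changes, lemma~\ref{l:cens} applies.

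Let $x$ be a vertex of $A_v$, and let $\xi_t^y$ be the configuration of $Y_{v,t}^y$ on
the inputs of $v$. Given the spins outside $A_v$, the density with respect to the Gibbs
measure on $A_v$ is still nonincreasing. By the FKG inequality, and averaging over the
labels,
\begin{equation}\label{e:up}
\E\,Y_{v,t}^+(x)\le\E\,\pi_v^{+,\xi_t^+}[x].
\end{equation}

For the lower bound, let $t':=t-W/2$. Freezing the boundary condition from time $t'$ on
decreases $Y_v^-$. By lemma~\ref{l:cens}, suppressing the updates outside $A_v$ after
time $t'$ decreases its distribution further. What remains is the dynamics on $A_v$
with the constant boundary condition $(-,\xi_{t'}^-)$. Lemma~\ref{l:rel} yields
\begin{equation}\label{e:low}
\E\,Y_{v,t}^-(x)\ge\E\,\pi_v^{-,\xi_{t'}^-}[x]-2\exp(-W^{1/5}).
\end{equation}

By lemma~\ref{l:inp}, one can apply lemma~\ref{l:amp} to~\eqref{e:low} for every
$t\ge W$, and, after a spin flip, to~\eqref{e:up} for every $t\le-W/2$. The choice
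$x=v$ gives the bounds on $M_j^\pm$. The choice of $x$ in $\Gamma_v$ and
lemma~\ref{l:sat} give the two saturation properties.
\end{proof}

\subsection{Comparison of driven processes with step processes}\label{ss:comp}

\begin{lemma}\label{l:comp}
Assume that $b$ switches upwards at time $0$.
\\
\textbf{(1)} For $y=\pm$, with probability at least $1-\eps_j/8$, $X_v^y=Y_v^y$ on
$\Gamma_v$ during $[-T_j/2,T_j/2]$.
\\
\textbf{(2)} With probability at least $1-\eps_j/8-12W^{-2}$, $Y_v^+=Y_v^-$ at $v$
during $[-T_j/2,T_j/2]$.
\end{lemma}

Part (2) implies $(\mathrm B_j)$.

\begin{proof}[Proof of lemma~\ref{l:comp}]
We begin with part (1). For every active or passive head $c\ne v$, of stage $i+1$, let
$$
I_c:=\big[-\tfrac34T_i,\tfrac34T_i\big]\ \mbox{ if $c$ is passive},\qquad
I_c:=\big[-\tfrac34T_{i+1},-\tfrac12T_i\big]\ \mbox{ if $c$ is active}.
$$
If $c$ is active, let $s_c:=-$. By~\eqref{e:phi}, in both cases, $b_c=s_c$ on $I_c$, and
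$I_c$ is at distance at least $W_{i+1}$ from the switching times of $b_c$. If $c$ is
active, $I_c$ is included in $\varphi_c+[-T_{i+1},-W_{i+1}]$.

Let $u$ be active of stage $i<K$. Let $\widehat A_u$ be the union of $A_u$ and of the
blocks of its inputs. Let $Q_u$ be the solution on $\widehat A_u$ with the constant
boundary condition $y$ at $\bar u$, and $s_c$ on the inputs of each input $c$ of $u$. If
$u$ is active of stage $K$, let $\widehat A_u:=A_u$ and $Q_u:=Z_u^{y,-}$.

Let $E$ be the event that the following holds.
\begin{itemize}
\item For every active or passive head $c\ne v$, the three processes $X_c^{-s_c}$,
$Y_c^{-s_c}$ and $Z_c^{-s_c,s_c}$ are $s_c$-saturated at $c$ during $I_c$.
\item For every active head $u$, of stage $i$, the set $\widehat A_u$, with the boundary
condition of $Q_u$, coalesces during $J_i:=[-\frac34T_i,-\frac12T_i]$.
\end{itemize}
For the first condition, we condition on the labels of $c$ and of its ancestors, and we
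use $(\mathrm C)$ and $(\mathrm A)$ at the stage of $c$, and lemma~\ref{l:sat}. For the
second one, we use lemma~\ref{l:rel}. There are $m^{4n_i}$ heads of stage $i$, hence
$$
1-\P[E]\le\exp(-W^{1/5})+\sum_{i>j}4\,m^{4n_i}\eps_i\le5\,m^{-16n_j}\le\eps_j/8.
$$
From now on, we assume that $E$ holds.

By~\eqref{e:sand}, $X_v^y$ and $Y_v^y$ are $s_c$-saturated at $c$ during $I_c$, for every
active or passive head $c\ne v$. Hence
\begin{equation}\label{e:agree}
X_v^y=Y_v^y\quad\mbox{on $\Gamma_c$ during $I_c$}.
\end{equation}
By~\eqref{e:phi}, they also agree during $[-\frac34T_K,\frac34T_K]$ on the inputs of the
active heads of stage $K$, and their value there is $-$ during $J_K$.

For an active head $u\ne v$, let $C_u$ be the set of the sites of $\widehat A_u$ which are
beyond $\Gamma_u$, and which are neither in nor beyond the screen of an input of $u$. The
boundary of $C_u$ is made of $\Gamma_u$ and of the screens of the inputs of $u$, or of the
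inputs themselves if $u$ has stage $K$. Define $C_v$ in the same way, with $\{\bar v\}$ in
place of $\Gamma_v$. Note that $C_v$ contains $v$ and $\Gamma_v$.

\begin{claim}\label{c:start}
For every active head $u$, of stage $i$, $X_v^y=Y_v^y$ on $C_u$ at time $-T_i/2$.
\end{claim}

By lemma~\ref{l:loc}, it is enough to check that both processes agree with $Q_u$ on
$\partial C_u$ during $J_i$. If $i<K$ and $c$ is an input of $u$, then $J_i\subset I_c$,
and $Q_u$ lies between $Z_c^{-,s_c}$ and $Z_c^{+,s_c}$ on $A_c$. Hence $Q_u$ is
$s_c$-saturated at $c$ during $J_i$, as are both processes. If $i=K$, all three have spin
$-$ on the inputs of $u$. If $u\ne v$, then $J_i\subset I_u$, and a comparison of the
boundary trajectories shows that $Q_u\le Y_u^+$ on $\widehat A_u$. Hence $Q_u$ is
$-$-saturated at $u$ during $J_i$, as are both processes. If $u=v$, all three have spin $y$
at $\bar v$. This proves claim~\ref{c:start}.

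We now propagate the agreement from stage $K$ to stage $j$. Let $R_i$ be the union of the
sets $C_u$ over the active heads of stage at least $i$, and of the screens of the active
heads of stage greater than $i$. The boundary of $R_i$ is made of three parts:
\begin{itemize}
\item the screens of the active heads of stage $i$ if $i>j$, and $\bar v$ if $i=j$;
\item the screens of the passive heads of stage greater than $i$;
\item the inputs of the active heads of stage $K$.
\end{itemize}
By claim~\ref{c:start}, the two processes agree on $R_K$ at time $-T_K/2$. Assume that they
agree on $R_i$ at time $-T_i/2$, for some $i>j$. By~\eqref{e:agree} and the sentence which
follows it, they agree on $\partial R_i$ during $[-T_i/2,-T_{i-1}/2]$. Hence they agree on
$R_i\cup\partial R_i$ at time $-T_{i-1}/2$, and, by claim~\ref{c:start}, on $R_{i-1}$ at
this time. By induction, they agree on $R_j$ at time $-T_j/2$. They agree on $\partial R_j$
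during $[-T_j/2,T_j/2]$, hence on $R_j$ during this interval. This proves part (1).

As regards part (2), consider the stem of the wire of $v$. This is a path, and one of its
sites $z$ is at distance at least $\ell_{k_j}/2$ from its two boundary sites. The solutions
on the stem with boundary conditions all-plus and all-minus differ at $z$, at a given time,
with probability at most $2\vartheta^{\ell_{k_j}/2}\le2W^{-5}$. By lemma~\ref{l:pers}, they
agree at $z$ during $[-T_j,T_j]$, outside an event of probability at most
$$
\ee\,(2T_j+1)\cdot2W^{-5}\le12W^{-2}.
$$
When they do, $Y_v^+$, $Y_v^-$ and $Q_v$ agree at $z$ during $[-T_j,T_j]$. One can then
repeat the proof of part (1), with $y=-$, with $Y_v^+$ in place of $X_v^y$, and with $z$ in
place of $\bar v$ in the definition of $C_v$. This proves lemma~\ref{l:comp}.
\end{proof}

\subsection{End of the proof of proposition~\ref{p:ind}}\label{ss:track}

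It remains to prove $(\mathrm C_j)$. By symmetry, one can assume that $s=+$. The interval
$I$ lies between two consecutive switching times of $b$. We cover it by three pieces: the
times within $T_j/2$ of the first one, the times within $T_j/2$ of the second one, and the
interval $[a,a']$, possibly empty, of the times at distance at least $T_j/2$ from both.

By lemma~\ref{l:comp} and $(\mathrm A_j)$, after a time shift, $X_v^-$ is $+$-saturated
during the first piece, outside an event of probability at most $\eps_j/8+m^{-17n_j}$. For
the second piece, a spin flip turns the switching time into an upward one, and the same
bound follows from the statements about $X_v^+$ and $Y_v^+$.

Consider the third piece, and assume that $j<K$. For every input $c$ of $v$, the interval
$I':=[a-T_j/4,a']$ is at distance at least $W_{j+1}$ from the switching times of $b_c$. Let
$s_c$ now denote the value of $b_c$ on $I'$. Among the last $B_j$ switching times of $b$
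before $a$, exactly $(B_j+1)/2$ are upwards. Hence the signs $s_c$ are i.i.d.\ with mean
$1/B_j$. Define $Q_v$ and $C_v$ as in section~\ref{ss:comp}, with these signs and with
$y=-$.

By $(\mathrm C_{j+1})$ and lemmas~\ref{l:sat} and~\ref{l:rel}, outside an event of
probability at most $\eps_j/8$, both $X_v^-$ and $Q_v$ are $s_c$-saturated at every input
$c$ during $I'$, and $\widehat A_v$ coalesces during $[a-T_j/4,a]$. Then $X_v^-=Q_v$ on
$\partial C_v$ during $I'$. By lemma~\ref{l:loc}, $X_v^-=Q_v$ on $C_v$ at time $a$, hence
during $[a,a']$.

At every time, the configuration $\xi$ of $Q_v$ on the inputs of $v$ is bounded below by
the i.i.d.\ signs $Z_c^{-,s_c}(c)$. By lemma~\ref{l:amp} and~\eqref{e:bal}, their mean is at
least
$$
\frac3{4B_j}-W^{-20}\ge2W^{-5}.
$$
Given the labels, $Q_v$ is in equilibrium, hence its mean spin at $x\in\Gamma_v$ is
$\E\,\pi_v^{-,\xi}[x]$. By lemmas~\ref{l:amp} and~\ref{l:sat}, $Q_v$ is $+$-saturated at $v$
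during $[a,a']$ with probability at least $1-m^{-17n_j}$. If $j=K$, the inputs of $v$ have
spin $+$ during $I'$, and the same argument applies with $Q_v=Z_v^{-,+}$.

Altogether, saturation fails with probability at most $3(\eps_j/8+m^{-17n_j})\le\eps_j$.
This proves $(\mathrm C_j)$, and proposition~\ref{p:ind}.

\subsection{End of the proof of theorem~\ref{t:main}}\label{ss:end}

Fix a head $v$ of stage $j_0$ and a vertex $o$ in $\Gamma_v$, and let $T:=T_{j_0}$. These do
not depend on $K$. Let $b$ be a $T$-slow signal.

For every $K\ge j_0$, consider the solution on $\Lambda(U)$, where $U$ is the set of all the
vertices of level less than $k_{K+1}$. The boundary trajectory is that of the driven process
on the descendants of $v$, and is $+$ elsewhere. Extend this solution by $+$ to the rest of
$V$, and let $\nu_t^K$ be its distribution at time $t$, averaged over the labels. On $A_v$,
this solution lies between $X_v^-$ and $X_v^+$. By $(\mathrm C_{j_0})$ and lemma~\ref{l:amp},
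for every $t$ at distance at least $T/4\ge W_{j_0}$ from the switching times of $b$,
\begin{equation}\label{e:fin}
b(t)\int\sigma(o)\,\nu_t^K(\dd\sigma)\ge\frac34-2\eps_{j_0}\ge\frac12.
\end{equation}
If $b$ is $\Theta$-periodic, the distribution of the boundary trajectory is invariant under
the time shift by $\Theta$, hence $\nu_{t+\Theta}^K=\nu_t^K$.

For every local function $f$, if $K$ is large enough, then, for every $t\le t'$,
\begin{equation}\label{e:fwd}
\nu_{t'}^K(f)-\nu_t^K(f)=\int_t^{t'}\nu_r^K(\LL f)\,\dd r.
\end{equation}
In particular, the functions $t\mapsto\nu_t^K(f)$ are eventually uniformly Lipschitz. By
compactness and a diagonal argument, along a subsequence, $\nu_t^K$ converges weakly to some
$\nu_t$ for every $t$. The family $(\nu_t)$ is weakly continuous, it
satisfies~\eqref{e:fin} and~\eqref{e:fwd}, and it is $\Theta$-periodic if $b$ is.

Since local functions form a core, \eqref{e:fwd} holds for $(\nu_t)$ and every $f$ in the
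domain of $\LL$. For such a function $f$, the derivative of $r\mapsto\nu_r(P_{t'-r}f)$
vanishes on $[t,t']$. Hence $\nu_tP_{t'-t}=\nu_{t'}$, and $(\nu_t)$ is an entire orbit. This
proves theorem~\ref{t:main}.

\section{Applications to periodic orbits and stationary measures}\label{s:appli}

\subsection{Proof of theorem~\ref{t:per}}\label{ss:per}

Let $\Theta\ge2T$, and apply theorem~\ref{t:main} to the signal with switching times
$t_q:=q\Theta/2$. This yields a $\Theta$-periodic orbit $(\nu_t)$. The magnetization at $o$ is
at least $1/2$ during
$$
I:=[T/4,\Theta/2-T/4],
$$
and at most $-1/2$ during $I+\Theta/2$. The orbit is continuous and not constant, hence its
smallest period is $\Theta/q$ for some integer $q\ge1$. If $q\ge2$, some period $\Theta'$ lies
in $[\Theta/3,2\Theta/3]$. The length of $I$ is at least $\Theta/4$, hence $I+\Theta'$ meets
$I+\Theta/2$, which is impossible. Hence $q=1$.

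\subsection{Proof of theorem~\ref{t:gibbs}}

With the notations of section~\ref{ss:per}, let
$$
\mu:=\frac1\Theta\int_0^\Theta\nu_t\,\dd t,\qquad
\mu':=\frac1\Theta\int_I\nu_t\,\dd t.
$$
Then $\mu$ is stationary, and $\mu'=f\mu$ for a function $f$ with values in $[0,1]$. Assume
that $\mu$ is reversible. Then $(P_t)$ is a self-adjoint contraction semigroup on $L^2(\mu)$,
and $\mu'P_t=(P_tf)\mu$. Since $\mu'P_\Theta=\mu'$, one has $P_\Theta f=f$. By the spectral
theorem, $P_tf=f$ for every $t$, hence $\mu'P_{\Theta/2}=\mu'$. This is impossible, since the
integral of $\sigma(o)$ is positive under $\mu'$ and negative under $\mu'P_{\Theta/2}$. Hence
$\mu$ is not reversible.

\subsection{Proof of theorem~\ref{t:ent}}

For every word $\omega$ in $\{\pm\}^N$, choose a signal which switches only at multiples of $T$
and which equals $\omega_q$ on $[qT,(q+1)T)$, for $0\le q<N$. Let $\nu^\omega$ be the
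corresponding orbit at time $T/2$. Under $\nu^\omega P_{qT}$, the magnetization at $o$ has sign
$\omega_q$ and absolute value at least $1/2$. Hence the first $N$ iterates of these $2^N$
measures are separated by an amount which does not depend on $N$, and the topological entropy is
at least $\log2$.

\subsection{Remarks}

First, the graph induced on $V$ is a tree of rectangles. Hence the four theorems hold for the
Ising model on a planar graph with bounded degrees and polynomial growth.

Second, property $(\mathrm C_j)$ holds whatever happens on the other side of $\bar v$. One can
therefore drive the heads of stage $j_0$ by unrelated signals, and prescribe simultaneously the
behavior of one site in each of their blocks.

Third, our value of $d_0$ is enormous, and we did not try to reduce it. The proof says nothing
about the dimensions $3\le d<d_0$.

Finally, the set $V$ depends on $\beta$ and is not periodic. This is allowed in the setting
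of~\cite{HolStr} and~\cite{JahKop}, but our results do not decide the case $V=\Z^d$. They show
that, in this case, a positive answer in every dimension cannot follow from reversibility,
attractiveness, spin-flip symmetry and polynomial growth alone.

\end{document}
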